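\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\tr}{tr}
\newcommand{\tri}{\vert\hspace{-1.5pt}\vert\hspace{-1.5pt}\vert}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Tf}{\mathcal{T}_{\mathrm{fin}}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wS}{\widetilde{S}}
\newcommand{\wT}{\widetilde{T}}
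\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Separable $C^*$-algebras, Lindenstrauss spaces and squares]
{Separable $C^*$-algebras and Lindenstrauss spaces not isomorphic to their squares}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We construct an infinite-dimensional separable $C^*$-algebra which is not isomorphic to its square as a Banach space. It is a unital AF algebra of type~I, and its finite powers are pairwise nonisomorphic. This cannot happen for separable commutative algebras (Miljutin, Bessaga--Pe\l czy\'nski) nor for separable nuclear algebras which are not of type~I (Kirchberg). The same method gives an isometric predual of $\ell_1$ which has no complex structure, and so is not isomorphic to any square, and a nontrivial metrizable Choquet simplex whose space of continuous affine functions is extremely non-complex. Thus some of the rigidity of the nonseparable $C(K)$ spaces of Koszmider, Mart\'{\i}n and Mer\'{\i} is already present among the closest separable relatives of the $C(K)$ spaces.
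\end{abstract}

\maketitle

\section{Introduction}

Given a Banach space $X$, we denote by $L(X)$ its algebra of bounded linear operators and by $X^p$ the direct sum of $p$ copies of $X$. The word \emph{isomorphic} always refers to the Banach space structure, also when the spaces are $C^*$-algebras. A \emph{Lindenstrauss space} is a real Banach space whose dual is isometric to some $L_1(\mu)$.

Our goal is to show that Banach's question, whether every infinite-dimensional space is isomorphic to its square, has a negative answer for separable $C^*$-algebras and for separable Lindenstrauss spaces. More precisely, we construct:
\begin{enumerate}
\item[(A)] a separable unital AF $C^*$-algebra of type~I, of infinite dimension, whose finite powers are pairwise nonisomorphic (Corollary~\ref{cor:unital});
\item[(B)] a real space $X_1$ whose dual is isometric to $\ell_1$ and which has no \emph{complex structure}, that is, no operator with square $-\Id$ (Corollary~\ref{cor:predual});
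\item[(C)] an infinite-dimensional metrizable Choquet simplex whose space $X_2$ of real continuous affine functions is \emph{extremely non-complex}, that is, $\|\Id+T^2\|=1+\|T^2\|$ for all $T\in L(X_2)$ (Theorem~\ref{thm:simplex}).
\end{enumerate}
Every square carries the complex structure $(x,y)\mapsto(-y,x)$, so neither $X_1$ nor $X_2$ is isomorphic to the square of any Banach space.

Two lines of research lead to these examples.

The first one concerns $C(K)$ spaces. Banach's question was answered in 1960, by C.~Bessaga and A.~Pe\l czy\'nski with the James space \cite{BP1} and by Z.~Semadeni with $C[0,\omega_1]$ \cite{Sem}. Much later, P.~Koszmider \cite{Kos} built $C(K)$ spaces with few operators. P.~Koszmider, M.~Mart\'{\i}n and J.~Mer\'{\i} \cite{KMM} used such spaces to give the first infinite-dimensional extremely non-complex spaces (see also \cite{KMM2}), and J.~Langemets \cite{Lan} has recently shown that all extremely non-complex spaces of dimension greater than one have the Daugavet property. These $C(K)$ spaces are nonseparable, and necessarily so: by the theorems of Miljutin and Bessaga--Pe\l czy\'nski \cite{AK,BP2}, $C(K)$ is isomorphic to its square for every infinite compact metric space $K$. One then wants to know how far it is necessary to go from the $C(K)$ spaces to find separable examples. The space of S.~Argyros and R.~Haydon \cite{AH} is an \emph{isomorphic} predual of $\ell_1$ without complex structure. However, it contains no copy of $c_0$, whereas every infinite-dimensional separable Lindenstrauss space contains a complemented one \cite{Zip}. By (B) and (C), there is no need to leave the class of Lindenstrauss spaces.

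The second line is the search for a noncommutative Miljutin theorem. E.~Kirchberg \cite{Kir} proved that all separable nuclear $C^*$-algebras which are not of type~I are isomorphic to each other, and hence to their squares. S.~Power \cite{Pow} proved this for AF algebras and discussed the classification of the AF algebras of type~I. By (A), this remaining class behaves differently from both the commutative class and Kirchberg's class. We know of no earlier infinite-dimensional separable $C^*$-algebra or Lindenstrauss space which has been shown not to be isomorphic to its square.

Our starting point is the method of \cite{KMM}. To an operator $T$ on $C(K)$ one associates, following D.~Werner \cite{Wer}, its diagonal $x\mapsto T^*(\delta_x)(\{x\})$. On a space with few operators, the diagonal of a product agrees with the product of the diagonals at most points. We obtain an averaged form of this property in separable spaces. Our spaces are built along a tree decorated with finite graphs, no one of which can imitate another. If the diagonal fails to be multiplicative at some level of the tree, then a certain bounded quantity has to increase there, and this cannot happen at many levels.

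Several ingredients have well-known ancestors. Making norms accumulate along extreme points which converge to averages of other extreme points is the idea behind the predual of $\ell_1$ of Y.~Benyamini and J.~Lindenstrauss \cite{BL}. Marking different places with incomparable objects recalls the coding in \cite{GM}. Multiplicative functionals on $L(X)$ go back to \cite{EM}. Our graphs come from the deletion method of P.~Erd\H{o}s \cite{Erd}, together with a count in the spirit of the entropy inequalities for random regular graphs \cite{BS}.

Section~\ref{sec:graphs} provides the graphs and section~\ref{sec:spaces} defines the three spaces. In section~\ref{sec:estimate} we prove one estimate which is valid for all of them. From it we deduce (A) in section~\ref{sec:algebra}, and (B) and (C) in section~\ref{sec:lind}.

\section{The combinatorial tool: foreign graphs}\label{sec:graphs}

Graphs are finite and simple. We write $w\simeq w'$ if the vertices $w,w'$ are equal or adjacent.

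\begin{definition}\label{def:foreign}
Let $G,H$ be graphs and $N\in\N$. We say that $H$ is \emph{$N$-foreign} to $G$ if $|E(F)|\leq 7|V(F)|$ for every graph $F$ which admits maps $c:V(F)\to V(G)$ and $\pi:V(F)\to V(H)$ such that
\begin{enumerate}
\item[(i)] $c$ maps the neighbours of each vertex $a$ injectively to neighbours of $c(a)$;
\item[(ii)] $\pi$ is at most $N$-to-one, and $\pi(a)\simeq\pi(b)$ whenever $a,b$ are adjacent.
\end{enumerate}
\end{definition}

\begin{remark}\label{rem:foreign}
By (i), the maximal degree of $F$ is at most that of $G$, and the girth of $F$ is at least that of $G$. In particular, $H$ is $N$-foreign to $G$ if $N|V(H)|$ is less than the girth of $G$, for then $F$ is a forest. The class of graphs which are $N$-foreign to $G$ is stable under subgraphs and disjoint unions, and it shrinks as $N$ grows.
\end{remark}

For a graph $\Gamma$, let $\Gamma^{(N)}$ be the result of erasing all edges having an end of degree greater than $N$.

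\begin{lemma}\label{lem:random}
For every $N\geq2$ there is $g(N)\geq N$ with the following property. Let $G$ have degrees at most $N$ and girth at least $g(N)$, and let $0<\lambda\leq N$. Let $\Gamma$ be the random graph on $n$ vertices whose edges appear independently with probability $\lambda/n$. Then $\Gamma^{(N)}$ is $N$-foreign to $G$ with probability tending to $1$ as $n\to\infty$.
\end{lemma}

\begin{proof}
Fix $r$ such that $2^r\geq4(2L+1)$, where $L=4N^4(4r+3)$. We require $g(N)>8r+2$, and one more condition will appear at the end. The constants $C_i$ depend only on $N$. Suppose that $F,c,\pi$ show that $H=\Gamma^{(N)}$ is not $N$-foreign to $G$.

\emph{Step 1: balancing the fibres of $c$.} Let $n_u=|c^{-1}(u)|$. At most $\min\{n_u,n_v\}$ edges of $F$ lie over an edge $uv$ of $G$. Hence at most $|V(F)|$ edges of $F$ lie over edges $uv$ with $n_u\leq n_v/N$. Each of the others belongs to one of the subgraphs $F_i$ induced on $\{a: N^i\leq n_{c(a)}<N^{i+2}\}$, $i\geq0$. Every vertex belongs to at most two $F_i$, so $|E(F_i)|>3|V(F_i)|$ for some $i$. Put $M=|V(F_i)|$, $U=c(V(F_i))$ and $q=|U|$. Then
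\begin{equation}\label{eq:fibres}
n_u\leq N^2M/q\qquad(u\in U).
\end{equation}
Removing vertices of degree at most two from $F_i$, one at a time, we reach a graph $F'$ of minimal degree at least three with $|E(F')|-|V(F')|>M$. Since $F'$ contains a cycle, so does the subgraph of $G$ induced on $U$. Thus $q\geq g(N)$.

\emph{Step 2: paths with private edges.} Let $Z\subset V(F')$ be a maximal set with mutual distances in $F'$ greater than $2r$, and let $s=|Z|$. The balls of radius $r$ around the points of $Z$ are disjoint and have at least $2^r$ elements each, while the balls of radius $2r$ cover $F'$. Therefore
\begin{equation}\label{eq:s}
2^rs\leq M<|E(F')|\leq N^{2r+2}s.
\end{equation}
In particular $s\leq n$, because $M\leq Nn$. A breadth-first search from $Z$ partitions $V(F')$ into trees $T_a$ with roots $a\in Z$ and depth at most $2r$. More than $M$ edges belong to none of these trees. By the girth assumption, each such edge joins two different trees, and no two of them join the same pair. Hence there are at least $M-Ns\geq M/2$ pairs $\{a,b\}\subset Z$ such that $T_a,T_b$ are joined by an edge and $\pi(a)\neq\pi(b)$. For these pairs, $c(a)$ and $c(b)$ are at distance at most $4r+1$ in $G$.

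Let $Y_a$ be the image under $\pi$ of the vertices of $T_a$ and their neighbours in $F'$. Every point of $Y_a$ is joined to $\pi(a)$ by a path of $H$ inside $Y_a$ of length at most $2r+1$. Every vertex of $H$ lies in at most $N(N+1)\leq2N^2$ of the sets $Y_a$. For a pair as above, $Y_a$ meets $Y_b$. Follow such a path in $Y_a$ from $\pi(a)$ towards $Y_b$, up to its first vertex $z_{ab}$ in $Y_b$, and continue by such a path in $Y_b$ to $\pi(b)$. This gives a simple path $P_{ab}$ of length between $1$ and $4r+2$, with a marked vertex $z_{ab}\in Y_a\cap Y_b$.

A vertex is the mark of at most $4N^4$ pairs, so each path contains the marks of at most $L$ pairs. A directed graph with out-degrees at most $L$ has a proper colouring with $2L+1$ colours, and $M/(2(2L+1))\geq2s$. So we can select $2s$ pairs in such a way that no selected path contains the mark of another selected pair. On each selected path choose an edge at its mark. We obtain a set $J$ of $2s$ edges, and each selected path contains exactly one of them.

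\emph{Step 3: counting.} Let $\Gamma_0$ be $\Gamma$ without the edges of $J$, and let $Z'=\{(\pi(a),c(a)):a\in Z\}$. Given $\Gamma_0$, $U$ and $s$, there are at most $(enq/s)^s$ possibilities for $Z'$. By \eqref{eq:fibres} and \eqref{eq:s}, each second coordinate occurs in $Z'$ at most $C_1s/q$ times. Hence at most $C_2s^2/q$ pairs of elements of $Z'$ have their second coordinates within distance $4r+1$. The two ends of an edge of $J$ are within distance $4r+1$, in $\Gamma_0^{(N)}$, of the first coordinates of such a pair. Thus $J$ is contained in a set of at most $C_3s^2/q$ pairs of vertices which is determined by $\Gamma_0$ and $Z'$. This leaves at most $(C_4s/q)^{2s}$ possibilities for $J$.

For $n\geq2N$, the probability of the outcome $\Gamma_0\cup J$ is at most $(2N/n)^{2s}$ times that of the outcome $\Gamma_0$. Summing over $\Gamma_0$, we bound the probability of failure by
$$
\sum_{U}\sum_{s=1}^n\Big(\frac{enq}{s}\Big)^s\Big(\frac{2NC_4s}{qn}\Big)^{2s}
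=\sum_{U}\sum_{s=1}^n\Big(\frac{C_5s}{qn}\Big)^s,
$$
where $U\subset V(G)$ and $q=|U|\geq g(N)$. If $g(N)\geq2C_5$, this is at most $2^{|V(G)|+1}/n$.
\end{proof}

\begin{prop}\label{prop:graphs}
Let $(D_i)$ be a sequence of positive integers. There are nonempty graphs $G_i$ with degrees at most $32D_i$, girth greater than $i$ and $|E(G_i)|\geq D_i|V(G_i)|$, such that $G_j$ is $N$-foreign to $G_i$ whenever $i\neq j$, $N\geq32\max\{D_i,D_j\}$ and $i\geq g(N)$.
\end{prop}

\begin{proof}
We choose $G_j$ inductively with girth greater than
$$
h_j=j\max\{1,|V(G_1)|,\dots,|V(G_{j-1})|\}.
$$
By Remark~\ref{rem:foreign}, this takes care of the case $j<i$.

To find $G_j$, put $D=D_j$ and take the random graph $\Gamma$ with $\lambda=4D$. Its expected number of edges is $2D(n-1)$. By Markov's inequality, an edge of $\Gamma$ survives in $\Gamma^{(32D)}$ with conditional probability at least $3/4$. The expected number of cycles of length at most $h_j$ is bounded in $n$. Erase an edge from each such cycle of $\Gamma^{(32D)}$. For large $n$, the resulting graph has at least $7Dn/5$ edges on average and never more than $16Dn$. So it has at least $Dn$ edges with probability at least $1/40$.

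This graph is a subgraph of $\Gamma^{(N)}$ for all $N\geq32D$. Only finitely many pairs $(i,N)$ satisfy $g(N)\leq i<j$, so Lemma~\ref{lem:random} gives an outcome with all the required properties.
\end{proof}

We will use foreignness through the following covering property.

\begin{lemma}\label{lem:cover}
Let $G,H$ have degrees at most $\Delta\in\N$, let $\kappa=\Delta(\Delta+1)$, and let $H$ be $N\kappa^2$-foreign to $G$. Let $\beta:V(H)\times V(G)\to[0,\infty)$ be such that, for each $w$, there are at most $N$ vertices $u$ with $\beta(w,u)\neq0$. Then there are sets $Z_{e,u},Z_{e,v}\subset V(H)$, for $e=uv\in E(G)$, such that
\begin{enumerate}
\item[(a)] if $w\simeq w'$, then $\{w,w'\}\subset Z_{e,u}$ or $\{w,w'\}\subset Z_{e,v}$;
\item[(b)] $\sum_{e}\sum_{u\in e}\sum_{w\in Z_{e,u}}\beta(w,u)\leq57\sum_{w,u}\beta(w,u)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call $\{(w,u),(w',v)\}$ a \emph{link over $e=uv$} if $w\simeq w'$. For each $e$ we will select at least one end of every link over $e$, and let $Z_{e,u}$ be the set of those $w$ for which $(w,u)$ has been selected for $e$. This gives (a): if $w\simeq w'$ and $w\notin Z_{e,u}$, then both $w$ and $w'$ are in $Z_{e,v}$.

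We first select all ends of weight zero. If the weights of the ends of a link differ by a factor of at least $\kappa$, we select the lighter end. A pair $(w,u)$ lies in at most $\kappa$ links, so these selections contribute at most $\sum\beta$ to the sum in (b).

Each remaining link lies inside one of the sets $R_i=\{\kappa^i\leq\beta<\kappa^{i+2}\}$, $i\in\mathbb Z$. Replace each element of $R_i$ by $\lfloor\beta/\kappa^i\rfloor$ copies of it. For each $e$, choose a maximal matching among the pairs of copies which correspond to links over $e$. The union of these matchings is a graph $F$ as in Definition~\ref{def:foreign}, with $N\kappa^2$ in place of $N$. Hence $|E(F)|\leq7\kappa^{-i}\sum_{R_i}\beta$.

By maximality, each link over $e$ inside $R_i$ has an end all of whose copies are used in the matching of $e$, and we select this end. The weight of an element of $R_i$ is at most $2\kappa^i$ times the number of its copies. So these selections contribute at most $4\kappa^i|E(F)|\leq28\sum_{R_i}\beta$. As each pair lies in at most two sets $R_i$, (b) follows.
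\end{proof}

\section{The three spaces}\label{sec:spaces}

For $n\in\N$ put
$$
D(n)=200\,n^3\,64^n\qquad\text{and}\qquad t_n=\tfrac12\,n^{-1/4}.
$$
We fix the graphs given by Proposition~\ref{prop:graphs} for a sequence in which each $D(n)$ appears infinitely often, and we orient their edges arbitrarily.

We use two countable forests. Their elements are \emph{nodes} and \emph{sites}, which alternate along the branches. Each node has a \emph{level} and a \emph{rank}, and the roots are the nodes of level $0$. The successors of a nonterminal node $x$ of level $j$ and rank $n$ are the sites $s=(x,k)$, $k\in\N$, which also have rank $n$. Each such site carries one of our graphs with parameter $D(n)$, denoted by $G_s=(V_s,E_s)$. The successors of $s$ are the nodes $(s,e,l)$ of level $j+1$, where $l\in\N$ and $e=(u,v)$ is either an edge in $E_s$ or a \emph{loop} $(u,u)$ with $u\in V_s$.
\begin{itemize}
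\item The forest $\Tf$ has roots $o_1,o_2,\dots$. In the tree of $o_n$ all nodes have rank $n$, and the terminal ones are those of level $n$.
\item The tree $\T_\infty$ has one root and no terminal nodes. Its nodes of level $j$ have rank $j+1$.
\end{itemize}
In each forest we assign the graphs level by level, never using the same term of the sequence $(G_i)$ twice. Proposition~\ref{prop:graphs} and Remark~\ref{rem:foreign} give the following.

\begin{fact}\label{fact:foreign}
Let $n,m,N\in\N$. For all but finitely many sites $s$ of rank $n$, every finite disjoint union of isolated vertices and of graphs $G_p$, with $p\neq s$ of rank at most $m$, is $N$-foreign to $G_s$.
\end{fact}

Let $\T$ be one of the two forests. We write $z^-$ for the immediate predecessor of $z\in\T$ and $[z]$ for the set formed by $z$ and its descendants. To each $z$ we attach a finite-dimensional algebra $B_z$ and, if $z$ is not a root, a unital positive contraction $\theta_z:B_{z^-}\to B_z$.

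For a node $x$ of level $j$, we let $B_x=M_2(\C)^{\otimes j}$ in the \emph{matrix case} and $B_x=\R$ in the \emph{scalar case}. For a site $s=(x,k)$, we let $B_s=\ell_\infty(V_s,B_x)$, and $\theta_s(b)$ is the constant function $b$. For $y=(s,(u,v),l)$ with $s$ of rank $n$, we let
$$
\theta_y(b)=\begin{cases}
b_u\otimes e_{11}+b_v\otimes e_{22}&\text{in the matrix case,}\\
(1-t_n)b_u+t_nb_v&\text{in the scalar case.}
\end{cases}
$$

A nonempty finite set $I\subset\T$ is \emph{initial} if it is closed under predecessors. Let $X_I$ consist of the families $a=(a_z)$, $a_z\in B_z$, such that $a_z=\theta_z(a_{z^-})$ for all $z\notin I$; for a root $z$ this means $a_z=0$. With the supremum norm, $X_I$ is isometric to the $\ell_\infty$-sum of the $B_z$, $z\in I$.

\begin{definition}
Let $X$ be the closure of $\bigcup_IX_I$ in the $\ell_\infty$-sum of all the $B_z$. We call this space $\A$ in the matrix case over $\Tf$, $X_1$ in the scalar case over $\Tf$, and $X_2$ in the scalar case over $\T_\infty$.
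\end{definition}

From now on $X$ is one of these three separable spaces. Let $P_I:X\to X_I$ be the norm-one projection which keeps the coordinates in $I$. As $I$ increases, $P_I$ tends strongly to $\Id$. We regard $B_z^*$ as a subspace of $X^*$ through $a\mapsto a_z$. The range of $P_I^*$ is then the $\ell_1$-sum of the $B_z^*$, $z\in I$.

The \emph{cell} of $p\in I$ is the union of $\{p\}$ and all $[z]$ with $z^-=p$ and $z\notin I$. The trees which miss $I$ form one more cell. A set is \emph{clopen} if it is a union of cells of some initial set $I$. For such a set $U$, multiplication by its indicator $1_U$ is a projection on $X$ which commutes with $P_J$ for all initial $J\supset I$. We denote its adjoint by $1_U$ as well. It satisfies
$$
\|\mu\|=\|1_U\mu\|+\|\mu-1_U\mu\|\qquad(\mu\in X^*).
$$
The sets $[z]$ are clopen, so the series in
\begin{equation}\label{eq:atom}
\mu_p:=1_{[p]}\mu-\sum_{z^-=p}1_{[z]}\mu
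\end{equation}
converges absolutely, and $\|\mu\|=\|\mu_p\|+\|\mu-\mu_p\|$. The functional $\mu_p$ vanishes on every $a\in\bigcup_IX_I$ with $a_p=0$, so $\mu_p\in B_p^*$.

Over $\Tf$ we have $\mu=\sum_n1_{[o_n]}\mu$, and iterating \eqref{eq:atom} gives $\mu=\sum_z\mu_z$. Thus $\A^*$ and $X_1^*$ are the $\ell_1$-sums of the spaces $B_z^*$.

Finally, we cut the cell of $p\in I$ into finitely many \emph{pieces}. One of them is $\{p\}$, and the others are called \emph{moving}. If $p$ is a node, the rest of its cell is a single moving piece. If $p$ is a site, there is one moving piece for each edge or loop $e$, namely the union of the sets $[(p,e,l)]$ with $(p,e,l)\notin I$. We put $1_{\{p\}}\mu=\mu_p$. For a moving piece $\alpha$, we let $1_\alpha\mu$ be the sum of the corresponding terms $1_{[z]}\mu$. The formulas for $\theta_y$ yield our last preliminary observation.

\begin{fact}\label{fact:pieces}
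If $\alpha$ is a piece of the cell of $p\in I$, then $P_I^*1_\alpha\mu\in B_p^*$. If $p$ is a site of rank $n$ and $\alpha$ is the moving piece of $(w,w')$, this functional depends only on the coordinates $w$ and $w'$. In the scalar case it is a multiple of $(1-t_n)\delta_w+t_n\delta_{w'}$.
\end{fact}

\section{The main estimate: diagonals of operators}\label{sec:estimate}

We identify a functional $\mu$ on a matrix algebra with a matrix by $\mu(b)=\operatorname{Tr}(b\mu)$, so that $\|\mu\|$ is the trace norm.

\begin{lemma}\label{lem:proj}
If $q_i$ are orthogonal projections with $\sum_iq_i\leq\Lambda 1$, then $\sum_i\|q_i\mu\|^2\leq\Lambda\|\mu\|^2$. In particular, every orthogonal projection $q$ satisfies
\begin{equation}\label{eq:proj}
\|q\mu\|^2\leq2\|\mu\|\big(\|\mu\|-\|(1-q)\mu\|\big).
\end{equation}
The same holds for multiplication on the right.
\end{lemma}

\begin{proof}
The seminorm $(\sum_i\|q_i\mu\|^2)^{1/2}$ is at most $\sqrt\Lambda$ on the rank-one matrices of norm one, whose convex hull is the unit ball. For \eqref{eq:proj}, apply this to $q$ and $1-q$.
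\end{proof}

For $T\in L(X)$ and a node $y$, the \emph{diagonal} of $T$ at $y$ is the operator
$$
T_y:B_y^*\longrightarrow B_y^*,\qquad T_y\psi=(T^*\psi)_y.
$$
For the rest of the section we fix $S,T\in L(X)$ of norm at most one. We want to estimate the defect $R_y=(ST)_y-T_yS_y$. Observe that
\begin{equation}\label{eq:defect}
R_y\psi=\big(T^*(S^*\psi-S_y\psi)\big)_y,\qquad\text{so that}\quad\|R_y\|\leq1.
\end{equation}

For an initial set $I$, consider the weak$^*$-continuous seminorm
$$
|\mu|_I=\|P_I^*\mu\|+\sum_{U\text{ cell of }I}\|P_I^*T^*1_U\mu\|\qquad(\mu\in X^*).
$$
It increases with $I$, and we put $\tri\mu\tri=\sup_I|\mu|_I$. Then $\|\mu\|+\|T^*\mu\|\leq\tri\mu\tri\leq2\|\mu\|$, and $\tri\mu\tri=\tri1_U\mu\tri+\tri\mu-1_U\mu\tri$ for clopen $U$. Truncating the series which define $1_\alpha\mu$ and passing to the limit, we get
\begin{equation}\label{eq:triple}
\tri\mu\tri\geq\sum_\alpha\big(\|1_\alpha\mu\|+\|T^*1_\alpha\mu\|\big),
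\end{equation}
where $\alpha$ runs over the pieces of any initial set. The bounded quantity announced in the introduction is
$$
\Phi(\psi)=\tri S^*\psi-S_y\psi\tri\in[0,2]\qquad(\psi\text{ a state of }B_y).
$$

Let $\varphi$ be a state of $B_x$ and let $s=(x,k)$. For $u\in V_s$, let $\varphi^u$ be the state $b\mapsto\varphi(b_u)$ of $B_s$. Let $e=(u,v)\in E_s$, let $y\in[(s,e,l)]$ be a node, and let $\theta_{s,y}:B_s\to B_y$ be the composition of the connecting maps. We say that a state $\psi$ of $B_y$ \emph{extends} $\varphi$ if $\psi\circ\theta_{s,y}$ is a convex combination of $\varphi^u$ and $\varphi^v$.

Such a state agrees on $X_I$ with $\varphi$ when $s\notin I$, and with $\psi\circ\theta_{s,y}$ when $(s,e,l)\notin I$. Therefore, in the weak$^*$ topology and uniformly over all extensions,
\begin{equation}\label{eq:conv}
\psi\to\varphi\ \text{ as }k\to\infty,\qquad \psi-\psi\circ\theta_{s,y}\to0\ \text{ as }l\to\infty.
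\end{equation}

In the matrix case, $Q_i$ denotes the contraction on $B_y^*$ which keeps only the two off-diagonal blocks with respect to the $i$th tensor factor. In the scalar case, $Q_i$ is the identity.

\begin{prop}\label{prop:main}
Let $x$ be a nonterminal node of level $j$ and rank $n$, and let $\varphi$ be a state of $B_x$. For every site $s=(x,k)$ with $k$ large enough, there are numbers $\gamma_e\geq0$, $e\in E_s$, whose average is at most $1/n$ and which have the following property. For each $e\in E_s$ and all $l$ large enough,
$$
\|Q_{j+1}R_y\psi\|^2\leq32\,n^{3/4}\Big(\Phi(\psi)-\Phi(\varphi)+\gamma_e+\frac8n\Big)
$$
for every node $y\in[(s,e,l)]$ and every state $\psi$ of $B_y$ which extends $\varphi$.
\end{prop}

\begin{proof}
Put $\eta=n^{-1/2}$, $\eps=\eta^2$, $\Lambda=n64^n$ and $Q=Q_{j+1}$.

\emph{Step 1: the choice of $k$.} Remove from $\T$ the node $x$ and the sets $[(x,k)]$ with $k>k_0$. If $\T=\Tf$, remove also the trees $[o_i]$ with $i>m$. Call the remaining clopen set $\Omega$, and put $\wS=1_\Omega S^*$. By \eqref{eq:atom}, we can fix $k_0$ and $m\geq n$ so large that
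$$
\|S^*\varphi-S_x\varphi-\wS\varphi\|\leq\eps\qquad\text{and}\qquad t_m\leq\eta.
$$
Then $\tri\wS\varphi\tri\geq\Phi(\varphi)-2\eps$. Choose an initial set $I_0\ni x$ such that $\Omega$ is a union of its cells and $|\wS\varphi|_{I_0}>\Phi(\varphi)-3\eps$.

Put $\Delta=32D(m)$ and $\kappa=\Delta(\Delta+1)$. Let $k>k_0$ be so large that $s=(x,k)$ satisfies the conclusion of Fact~\ref{fact:foreign} for $m$ and $N=2^m\Lambda\kappa^2$, and that
\begin{equation}\label{eq:lower}
|\wS\psi|_{I_0}\geq\Phi(\varphi)-4\eps
\end{equation}
for all extensions $\psi$ of $\varphi$ at nodes of $[s]$. The latter is possible by \eqref{eq:conv}. Put $I=I_0\cup\{s\}$ and $\wT=P_I^*T^*$. Since $TP_I$ has finite rank, there is an initial set $J\supset I$ with
\begin{equation}\label{eq:J}
\|\wT-\wT P_J^*\|\leq\eps.
\end{equation}

\emph{Step 2: the numbers $\gamma_e$.} Let $H$ be the disjoint union of one vertex for each node in $J\cap\Omega$ and of the graphs $G_p$ for the sites $p\in J\cap\Omega$, where the edges of $G_p$ are erased if $p$ has rank greater than $m$. Such sites occur only when $X=X_2$. As $s\notin\Omega$, the graph $H$ is $2^m\Lambda\kappa^2$-foreign to $G_s$. Each vertex $w$ of $H$ corresponds to a coordinate algebra $B_w$, which is a full matrix algebra of order at most $2^m$ (or $\R$). The range of $P_J^*1_\Omega$ is the $\ell_1$-sum of the spaces $B_w^*$.

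Let $d\leq2^n$ be the order of the matrices in $B_x$. For $u\in V_s$ and a matrix unit $f$ of $B_x$, let $f^u\in X_I$ have the coordinate $f$ at the vertex $u$ of $s$, all its other coordinates in $I$ being zero. Fix $w$ and put $b_{u,f}=(Tf^u)_w\in B_w$. For all choices of signs $\|\sum_u\pm b_{u,f}\|\leq1$, and averaging over the signs gives $\sum_ub_{u,f}^*b_{u,f}\leq1$. Let $q_{wu}$ be the spectral projection of $\sum_fb_{u,f}^*b_{u,f}$ for the interval $(\eta^2d^{-4},\infty)$. Then
\begin{equation}\label{eq:sumq}
\sum_{u\in V_s}q_{wu}\leq d^6\eta^{-2}1\leq\Lambda1.
\end{equation}
Taking traces, we see that at most $2^m\Lambda$ of these projections are nonzero. For $\mu\in B_w^*$, the coordinate $(\wT\mu)_u\in B_x^*$ takes the value $\mu(b_{u,f})$ at $f$. Since $\|b_{u,f}(1-q_{wu})\|\leq\eta d^{-2}$ and there are $d^2$ matrix units,
\begin{equation}\label{eq:read}
\|(\wT\mu)_u\|\leq\|q_{wu}\mu\|+\eta\|\mu\|\qquad(\mu\in B_w^*).
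\end{equation}

Put $\sigma^u=P_J^*\wS\varphi^u$ and $\beta(w,u)=\|q_{wu}\sigma^u_w\|$, so that $\sum\beta\leq|V_s|$. Take the sets given by Lemma~\ref{lem:cover} for $G_s$, $H$ and $\beta$. For $e=(u,v)\in E_s$ define
$$
\gamma_e=\sum_{w\in Z_{e,u}}\beta(w,u)+\sum_{w\in Z_{e,v}}\beta(w,v)
+\sum_w\big(\|q_{wu}\sigma^v_w\|+\|q_{wv}\sigma^u_w\|\big).
$$
For fixed $v$, the sum of $\|q_{wu}\sigma^v_w\|$ over all $w$ and all neighbours $u$ of $v$ is at most $(\Lambda\deg v)^{1/2}$, by \eqref{eq:sumq} and Lemma~\ref{lem:proj}. Consequently,
$$
\frac1{|E_s|}\sum_{e}\gamma_e\leq\frac{57|V_s|+(2\Lambda|V_s||E_s|)^{1/2}}{|E_s|}
\leq\frac{57}{D(n)}+\Big(\frac{2\Lambda}{D(n)}\Big)^{1/2}\leq\frac1n.
$$

\emph{Step 3: the increment of $\Phi$ controls all cancellation.} Fix $e=(u,v)\in E_s$. For $l$ large enough we have $(s,e,l)\notin J$, and all $y,\psi$ as in the statement satisfy:
\begin{enumerate}
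\item[(a)] $\mu:=P_J^*\wS\psi$ is within $\eps$ of a convex combination of $\sigma^u$ and $\sigma^v$;
\item[(b)] $\|(T^*\nu)_y\|\leq\eps\|\nu\|$ for all $\nu$ in the range of $P_J^*$.
\end{enumerate}
Indeed, that range is finite-dimensional, so (a) follows from \eqref{eq:conv} and (b) from $\sum_l\|1_{[(s,e,l)]}T^*\nu\|<\infty$. Fix such $l,y,\psi$.

For the pieces $\alpha$ of $J$ contained in $\Omega$, put $\lambda^\alpha=1_\alpha\wS\psi$ and $\mu^\alpha=P_J^*\lambda^\alpha$. Then $\sum_\alpha\lambda^\alpha=\wS\psi$, $\sum_\alpha\mu^\alpha=\mu$ and $\sum_\alpha\|\lambda^\alpha\|\leq1$. Consider the nonnegative numbers
\begin{gather*}
\rho_0=\|S^*\psi-S_y\psi-\wS\psi\|\leq 1,\qquad
\rho_1=\sum_\alpha\|\lambda^\alpha\|-\|\mu\|,\\
\rho_2=\sum_\alpha\big(\|T^*\lambda^\alpha\|-\|\wT\lambda^\alpha\|\big).
\end{gather*}
As $y\notin\Omega$, we have $\Phi(\psi)\geq\rho_0+\tri\wS\psi\tri$. The pieces of $J$ refine the cells of $I$, so \eqref{eq:triple} gives
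$$
\Phi(\psi)\geq\rho_0+\rho_1+\rho_2+\|\mu\|+\sum_\alpha\|\wT\lambda^\alpha\|
\geq\rho_0+\rho_1+\rho_2+|\wS\psi|_I.
$$
By \eqref{eq:lower},
\begin{equation}\label{eq:losses}
\rho_0+\rho_1+\rho_2\leq\Phi(\psi)-\Phi(\varphi)+4\eps.
\end{equation}

\emph{Step 4: mass at $y$ is seen at both ends of $e$.} We claim that every $\xi\in X^*$ satisfies
\begin{equation}\label{eq:local}
\|Q\xi_y\|^2\leq8n^{1/4}\|\xi\|\,h,\qquad\text{where }h=\|\xi\|-\|P_I^*\xi\|+\|(P_I^*\xi)_u\|,
\end{equation}
and likewise with $v$ in place of $u$. Let $\zeta=\xi_y$. The functional $P_I^*\zeta=\zeta\circ\theta_{s,y}$ is supported on the coordinates $u$ and $v$, and $\|\xi-\zeta\|=\|\xi\|-\|\zeta\|$. Estimating the part of $P_I^*\xi$ outside the coordinate $u$, we get
$$
\|P_I^*\xi\|-\|(P_I^*\xi)_u\|\leq\|(P_I^*\zeta)_v\|+\|\xi\|-\|\zeta\|,
$$
that is, $\|\zeta\|-\|(P_I^*\zeta)_v\|\leq h$.

In the scalar case this gives $t_n\|\zeta\|\leq h$, and \eqref{eq:local} follows. In the matrix case, let $q=1\otimes e_{11}\otimes1$, with $e_{11}$ in position $j+1$. Then $\|(P_I^*\zeta)_v\|\leq\|(1-q)\zeta(1-q)\|$. By \eqref{eq:proj}, both $\|q\zeta\|^2$ and $\|\zeta q\|^2$ are at most $2\|\zeta\|h$. Since $Q\zeta=q\zeta(1-q)+(1-q)\zeta q$, we again obtain \eqref{eq:local}. The argument for $v$ is symmetric.

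By \eqref{eq:defect} and (b), $R_y\psi$ is within $\rho_0+\eps$ of the sum of $(T^*\lambda^\alpha)_y$ over the moving pieces. So \eqref{eq:local} and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:almost}
\|QR_y\psi\|\leq\rho_0+\eps+\big(8n^{1/4}(\rho_2+W)\big)^{1/2},
\end{equation}
where
$$
W=\sum_{\alpha\text{ moving}}\min\big\{\|(\wT\lambda^\alpha)_u\|,\|(\wT\lambda^\alpha)_v\|\big\}.
$$

\emph{Step 5: the estimate of $W$.} By \eqref{eq:J}, replacing each $\lambda^\alpha$ by $\mu^\alpha$ changes $W$ by at most $\eps$. Let $\alpha$ be moving. By Fact~\ref{fact:pieces}, $\mu^\alpha$ is supported on a set $\{w,w'\}$ with $w\simeq w'$ in $H$, unless $\alpha$ belongs to a site of rank greater than $m$. In that case we are in the scalar setting, and $\mu^\alpha$ is supported on a single vertex up to an error of at most $t_m\|\mu^\alpha\|\leq\eta\|\mu^\alpha\|$. Now Lemma~\ref{lem:cover}(a) and \eqref{eq:read} yield
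$$
W\leq\eps+2\eta+\sum_{w\in Z_{e,u}}\sum_\alpha\|q_{wu}\mu^\alpha_w\|+\sum_{w\in Z_{e,v}}\sum_\alpha\|q_{wv}\mu^\alpha_w\|,
$$
where we let $\alpha$ run over all the pieces in $\Omega$ again.

Inequality \eqref{eq:proj} implies $\|q\nu\|\leq\eta\|\nu\|+\eta^{-1}(\|\nu\|-\|(1-q)\nu\|)$. Moreover, $\sum_\alpha\|(1-q)\mu^\alpha_w\|\geq\|\mu_w\|-\|q\mu_w\|$. Hence every projection $q\in B_w$ satisfies
$$
\sum_\alpha\|q\mu^\alpha_w\|\leq\eta\sum_\alpha\|\mu^\alpha_w\|
+\eta^{-1}\Big(\sum_\alpha\|\mu^\alpha_w\|-\|\mu_w\|+\|q\mu_w\|\Big).
$$
The numbers $\sum_\alpha\|\mu^\alpha_w\|-\|\mu_w\|$ are nonnegative, and their sum over $w$ is at most $\rho_1$. By (a),
$$
\sum_{w\in Z_{e,u}}\|q_{wu}\mu_w\|+\sum_{w\in Z_{e,v}}\|q_{wv}\mu_w\|\leq\gamma_e+2\eps.
$$
Altogether,
$$
W\leq\eps+4\eta+\eta^{-1}(2\rho_1+\gamma_e+2\eps)\leq n^{1/2}(2\rho_1+\gamma_e+7\eps).
$$
Inserting this into \eqref{eq:almost}, we obtain
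\begin{align*}
\|QR_y\psi\|^2&\leq4(\rho_0+\eps)+16n^{1/4}(\rho_2+W)\\
&\leq32n^{3/4}(\rho_0+\rho_1+\rho_2+\gamma_e+4\eps),
\end{align*}
and \eqref{eq:losses} finishes the proof.
\end{proof}

We only need the proposition on average. Fix a free ultrafilter $\U$ on $\N$. For a bounded function $f$ on the nodes and a nonterminal node $x$, put
$$
\M f(x)=\lim_{k\to\U}\frac1{|E_{(x,k)}|}\sum_{e\in E_{(x,k)}}\lim_{l\to\U}f\big((x,k),e,l\big).
$$
If there are nodes $r$ levels above $x$, then $f\mapsto\M^rf(x)$ is a mean (a positive functional with value $1$ at the constant $1$). It depends only on the values of $f$ at those nodes $r$ levels above $x$ which are reached through edges. When $\M^r$ is applied to an expression, the variable is always $y$.

\begin{corollary}\label{cor:main}
Let $x$ have level $j$ and rank $n$, let $\varphi$ be a state of $B_x$, and let $r\geq1$. Suppose that the nodes $y$ just described exist, and that each is given a state $\psi_y$ extending $\varphi$. Then
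$$
\M^r\big(\|Q_{j+1}R_y\psi_y\|^2\big)(x)\leq32\,n^{3/4}\Big(\M^r\big(\Phi(\psi_y)\big)(x)-\Phi(\varphi)+\frac9n\Big).
$$
\end{corollary}

\section{The first example: an AF algebra}\label{sec:algebra}

In the matrix case the maps $\theta_z$ are $*$-homomorphisms, so $\A$ is a separable AF $C^*$-algebra. It is the $c_0$-sum of the algebras $1_{[o_n]}\A$, each of which embeds into a product of matrix algebras of order at most $2^n$. Hence all irreducible representations of $\A$ are finite-dimensional, and $\A$ is of type~I. On the nodes of $\Tf$ we use the mean
$$
\m(f)=\lim_{n\to\U}\frac1n\sum_{i=1}^n\M^if(o_n).
$$

\begin{theorem}\label{thm:trace}
There is a linear functional $\tau$ on $L(\A)$ such that $\|\tau\|=\tau(\Id)=1$ and $\tau(ST)=\tau(TS)$ for all $S,T\in L(\A)$.
\end{theorem}

\begin{proof}
Let $\tr$ denote the trace of an operator on $B_y^*$ divided by $\dim B_y^*$, and put $\tau(T)=\m(\tr T_y)$. Clearly $\tau(\Id)=1$ and $|\tau(T)|\leq\|T\|$. Since $\tr(T_yS_y)=\tr(S_yT_y)$, it suffices to show that $\m(|\tr R_y|)=0$ for all $S,T$ of norm at most one.

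We first express $\tr$ through product states. Choose uniformly one of the three Pauli matrices $\sigma$ and a sign $\pm$, and put $\omega=(1\pm\sigma)/2$, which is a state of $M_2(\C)$. By a further independent choice, put $b=\pm\sigma$ (with the same sign) with probability $3/4$, and $b=1$ with probability $1/4$. Then $b$ has zero diagonal with probability $1/2$, and
$$
\E(\omega\otimes b)=\frac14\sum_{\sigma\in\{1,\sigma_1,\sigma_2,\sigma_3\}}\frac\sigma2\otimes\sigma.
$$
Take independent copies $(\omega_i,b_i)$ of this pair, and regard $\psi_i=\omega_1\otimes\dots\otimes\omega_i$ as a state at every node of level $i$. Then $\psi_i$ extends $\psi_j$ for $0\leq j<i$, where $\psi_0$ is the state of $\C$. The families $(\sigma/2)$ and $(\sigma)$ are dual bases. So, for $y$ of level $i$,
$$
\tr R_y=\E\big[(R_y\psi_i)(b_1\otimes\dots\otimes b_i)\big].
$$
If $b_h$ has zero diagonal, the expression in brackets does not change when $R_y\psi_i$ is replaced by $Q_hR_y\psi_i$. Therefore, for $1\leq r\leq i$,
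\begin{equation}\label{eq:tr}
|\tr R_y|\leq2^{-r}+\sum_{h=1}^r\E\|Q_{i-h+1}R_y\psi_i\|.
\end{equation}

Fix $r\leq n$, and put $f_i=\E\,\M^i(\Phi(\psi_i))(o_n)\in[0,2]$ for $0\leq i\leq n$. For $1\leq h\leq r\leq i\leq n$, Corollary~\ref{cor:main} at the nodes of level $i-h$ gives
$$
\E\,\M^i\big(\|Q_{i-h+1}R_y\psi_i\|^2\big)(o_n)\leq32n^{3/4}\big(f_i-f_{i-h}+9/n\big).
$$
The sum of the right-hand sides over $i=r,\dots,n$ telescopes and is at most $32n^{3/4}(2r+9)$. By \eqref{eq:tr} and the Cauchy--Schwarz inequality,
$$
\frac1n\sum_{i=1}^n\M^i(|\tr R_y|)(o_n)\leq\frac rn+2^{-r}+r\big(32(2r+9)\big)^{1/2}n^{-1/8}.
$$
It remains to let $n\to\infty$ and then $r\to\infty$.
\end{proof}

\begin{theorem}\label{thm:powers}
The Banach spaces $\A^p$ and $\A^q$ are isomorphic only if $p=q$.
\end{theorem}

\begin{proof}
Write an isomorphism $\A^p\to\A^q$ and its inverse as matrices $(U_{ij})$ and $(V_{ji})$ with entries in $L(\A)$. Then
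\[
p=\sum_{i,j}\tau(V_{ji}U_{ij})=\sum_{i,j}\tau(U_{ij}V_{ji})=q.\qedhere
\]
\end{proof}

Being a $c_0$-sum of nonzero spaces, $\A$ contains a complemented copy of $c_0$. Hence it is isomorphic to $\A\oplus\C$, that is, to its unitization. Moreover, $M_p(A)$ is isomorphic to $A^{p^2}$ for every $C^*$-algebra $A$. This gives example (A).

\begin{corollary}\label{cor:unital}
There is an infinite-dimensional separable unital AF $C^*$-algebra $A$ of type~I, with separable dual, such that the Banach spaces $A,A^2,A^3,\dots$ are pairwise nonisomorphic. In particular, no two of the algebras $M_p(A)$ are isomorphic as Banach spaces.
\end{corollary}

\begin{remark}
By Kirchberg's theorem quoted in the introduction, every separable nuclear example has to be of type~I.
\end{remark}

\section{More examples: Lindenstrauss spaces}\label{sec:lind}

In the scalar case the only state at a node $y$ is the evaluation $\delta_y$, and it extends $\delta_x$ whenever $y$ is reached from $x$ through edges. The diagonal $T_y$ and the defect $R_y$ are real numbers. This allows us to replace the trace by a multiplicative functional.

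\begin{lemma}\label{lem:character}
Let $X$ be $X_1$ or $X_2$. Suppose that some mean on the nodes annihilates the function $R_y^2$ for all $S,T\in L(X)$. Then there is a unital algebra homomorphism $\chi:L(X)\to\R$. Consequently, $X$ has no complex structure, and $X^p$ is not isomorphic to a complemented subspace of $X^q$ if $p>q$.
\end{lemma}

\begin{proof}
The mean is a Radon probability measure on the Stone--\v{C}ech compactification of the set of nodes. Take an ultrafilter $\mathcal V$ in its support. Then $\lim_{\mathcal V}R_y=0$ for all $S,T$, so $\chi(T)=\lim_{\mathcal V}T_y$ is linear, unital and multiplicative.

If $T^2=-\Id$, then $\chi(T)^2=-1$, which is impossible. If the identity of $X^p$ factors through $X^q$, we apply $\chi$ to the matrix entries and factor the identity of $\R^p$ through $\R^q$.
\end{proof}

\begin{theorem}\label{thm:predual}
The dual of $X_1$ is isometric to $\ell_1$, and there is a unital algebra homomorphism from $L(X_1)$ onto $\R$.
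\end{theorem}

\begin{proof}
We saw in section~\ref{sec:spaces} that $X_1^*$ is the $\ell_1$-sum of the spaces $B_z^*$, and these are finite-dimensional $\ell_1$-spaces. Let $S,T$ have norm at most one, and put $f_i=\M^i(\Phi(\delta_y))(o_n)$. Corollary~\ref{cor:main} with $r=1$ gives
$$
\frac1n\sum_{i=1}^n\M^i(R_y^2)(o_n)\leq32n^{-1/4}\sum_{i=1}^n\Big(f_i-f_{i-1}+\frac9n\Big)\leq352\,n^{-1/4}.
$$
Hence $\m(R_y^2)=0$. By homogeneity this holds for all $S,T$, and Lemma~\ref{lem:character} applies.
\end{proof}

\begin{corollary}\label{cor:predual}
There is an isometric predual of $\ell_1$ which has no complex structure and contains no complemented copy of its square.
\end{corollary}

Finally, we turn to $X_2$. It is the closure of an increasing sequence of spaces isometric to finite-dimensional $\ell_\infty$-spaces, so it is a separable Lindenstrauss space \cite{LL}. It is also a closed space of bounded real functions on a countable set, and it contains the constants. Hence it is the space of continuous affine functions on its state space, which is a metrizable Choquet simplex (see \cite{Lac}). The last step of the next proof, from a nonnegative diagonal to the Daugavet equation, follows \cite{Wer} and \cite[\S3]{KMM}.

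\begin{theorem}\label{thm:simplex}
The space $X_2$ is extremely non-complex. Moreover, it contains no complemented copy of its square.
\end{theorem}

\begin{proof}
For a node $x$ of level $j$, consider the mean
$$
\m_x(f)=\lim_{n\to\U}\frac1n\sum_{i=n+1}^{2n}\M^{i-j}f(x).
$$
Let $S,T$ have norm at most one, and put $f_i=\M^{i-j}(\Phi(\delta_y))(x)$. The nodes of level $i-1$ have rank $i$. So, for $n\geq j$, Corollary~\ref{cor:main} gives
$$
\sum_{i=n+1}^{2n}i^{-3/4}\,\M^{i-j}(R_y^2)(x)\leq32\sum_{i=n+1}^{2n}\Big(f_i-f_{i-1}+\frac9i\Big)\leq352.
$$
It follows that $\m_x(R_y^2)=0$, and hence $\m_x(|R_y|)=0$. By homogeneity this holds for all $S,T$, and Lemma~\ref{lem:character} gives the second assertion.

Now let $T\in L(X_2)$ and take $S=T$. The number $g_y=(T^2)_y=T_y^2+R_y$ is at least $-|R_y|$. Thus, for every node $y$ and every $a\in X_2$ with $\|a\|\leq1$,
\begin{align*}
\|\Id+T^2\|\geq\|\delta_y+(T^2)^*\delta_y\|&=\|(T^2)^*\delta_y\|-|g_y|+|1+g_y|\\
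&\geq(T^2a)_y+1-2|R_y|.
\end{align*}
By \eqref{eq:conv}, $\M$ fixes the function $y\mapsto b_y$ for every $b\in X_2$. Applying $\m_x$, we therefore get
$$
\|\Id+T^2\|\geq1+(T^2a)_x.
$$
The evaluations at the nodes norm $X_2$, because the value of $b\in X_2$ at a vertex $u$ of a site $s$ is the limit of its values at the nodes $(s,(u,u),l)$. Taking the supremum over $x$ and $a$, we conclude that $\|\Id+T^2\|\geq1+\|T^2\|$.
\end{proof}

\begin{remark}
Like the spaces of \cite[\S4]{KMM}, the space $X_2$ has many operators. It has the Daugavet property by \cite{Lan}, so its dual is nonseparable. Every separable Lindenstrauss space with nonseparable dual contains a complemented copy of $C(2^\omega)$ \cite{LL}.
\end{remark}

\end{document}
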